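# Compression of $C^0$-small maps and commutators of symplectic homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh and Müller proved that the Hamiltonian homeomorphisms form a normal subgroup of the group of symplectic homeomorphisms. We show that on every connected non-compact symplectic manifold of dimension $2n$ the quotient $Sympeo^c_0/Hameo^c$ is *nilpotent*, of class at most $2n$. It remains nilpotent when $Hameo^c$ is replaced by the smallest nontrivial normal subgroup. For a ball of any dimension, the commutator subgroup of $Sympeo^c$ is simple and lies in $Hameo^c$, and $C^0$-small fragmentation holds. For closed manifolds we obtain nilpotency after stabilization.

The main tool is a compression theorem: modulo commutators with Hamiltonian diffeomorphisms, the support of a $C^0$-small map can be moved along any *smooth* isotopy, regardless of volume or symplectic capacity.

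## Contents

1. Introduction
2. Hamiltonian words and $C^0$-small homeomorphisms
3. The compression theorem
4. Fragmentation and isolated singularities
5. Normal subgroups of the group of symplectic homeomorphisms
6. The closed case and open problems

Appendix: Darboux charts with a prescribed coordinate

## §1. Introduction

Throughout, $(M,\omega)$ is a connected symplectic manifold of dimension $2n$ without boundary. For a compact set $K\subset M$, let $Symp_K$ be the group of symplectic diffeomorphisms supported in $K$, and $Ham_K$ the group of time-one maps of Hamiltonians supported in $K$. Their $C^0$-closures among homeomorphisms are denoted $Sympeo_K$ and $\overline{Ham}_K$. Taking the union over $K$ gives $Ham^c$, $Sympeo^c$ and $\overline{Ham}{}^c$. The subgroup $Sympeo_0^c$ consists of the maps joined to the identity by a path in some $Sympeo_K$. When $M$ is closed we omit the superscript $c$.

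A homeomorphism $h$ belongs to $Hameo^c$ if there are smooth Hamiltonians $H_i$, supported in a common compact set and Cauchy for the norm
$$\|H\|=\int_0^1(\max H_t-\min H_t)\,dt,$$
whose paths $\phi^t_{H_i}$ converge, uniformly and together with their inverses, to a path of homeomorphisms ending at $h$. Our starting point is the following result.

**Theorem [OM, Theorems 4.4, 4.5 and §6].** *$Hameo^c(M,\omega)$ is a normal subgroup of $Sympeo^c(M,\omega)$, contained in $Sympeo^c_0(M,\omega)$.*

Oh and Müller asked whether $Hameo$ is the commutator subgroup of $Sympeo_0$, and whether it is simple [OM, Problem (4)].

For surfaces much is now known. The group $Hameo$ is a proper subgroup of $\overline{Ham}$ [CHS1], [CHS2], [PS], [CHMSS1]. On the disc and the sphere, the commutator subgroup of the area-preserving homeomorphism group is simple and is properly contained in $Hameo$ [CHMSS2]. These results on commutators depend on fragmentation. For area-preserving homeomorphisms it is due to Fathi [Fa], and quantitative versions appear in [LR], [EPP], [Sey], [Ser]. The proofs use surface topology.

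In higher dimensions, the closest result we know is that of Alizadeh [Al], who used pseudoholomorphic curves to prove extension, fragmentation and Hofer approximation results for $D^2\times D^2$. Banyaga [Ba2] showed that $Hameo$ contains the commutators of *strong* symplectic homeomorphisms, whose definition includes a Hofer-like convergence. The standard $\mathbb R^{2n}$ is an easy case for commutators, since each compact set can be displaced by a Hamiltonian diffeomorphism. Volume prevents this in a ball. Whether the symplectic homeomorphism group of a ball of dimension at least four is simple is an open question; see [MSS].

Our results hold in every dimension, and their hypotheses involve only the underlying smooth manifold.

**Definition 1.1.** For non-compact $M$, let $c(M)$ be the least integer $c\geq1$ such that each compact $K\subset M$ admits $\theta_0,\dots,\theta_c\in Diff_0^c(M)$ with
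$$\theta_0(K)\cap\dots\cap\theta_c(K)=\emptyset .$$

We always have $c(M)\le 2n$, and $c(M)\le2$ for Weinstein manifolds. We have $c(M)=1$ for subcritical Weinstein manifolds and whenever $M$ is diffeomorphic to some $Y\times\mathbb R$, in particular for balls (Lemma 5.1).

**Theorem I.** *Let $M$ be non-compact, and let $G$ be $Sympeo_0^c(M,\omega)$ or $\overline{Ham}{}^c(M,\omega)$. Then $G$ has a smallest nontrivial normal subgroup $N$. This subgroup is simple and contained in $Hameo^c(M,\omega)$, and*
$$G/N\ \text{ is nilpotent of class at most }\ c(M)\le 2n .$$
*If $c(M)=1$, then*
$$N=[G,G]=[Hameo^c,Hameo^c]\subset Hameo^c .$$

The existence and simplicity of $N$ follow from a classical argument [Ep]. The new assertion is the one about $G/N$. For a round ball both choices of $G$ equal $Sympeo^c$ (Remark 4.1). Its nontrivial normal subgroups are therefore exactly the subgroups containing the commutator subgroup.

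The proof uses the following maps. Fix a Riemannian metric and call $|h|=\sup_x d(x,h(x))$ the *size* of $h$.

**Definition 1.2.** A *Hamiltonian word* is a map of the form
$$W(h)=(g_1h^{\epsilon_1}g_1^{-1})\cdots(g_rh^{\epsilon_r}g_r^{-1}),\qquad h\in Homeo^c(M),$$
with fixed $g_i\in Ham^c(M,\omega)$ and $\epsilon_i=\pm1$. Its *degree* is $\sum\epsilon_i$.

**Theorem II.** *Let $M$ be closed or non-compact. Suppose that $K$ is compact, $V$ is open, and $\theta(K)\subset V$ for some $\theta\in Diff_0^c(M)$. There are a Hamiltonian word $W$ of degree one and constants $\delta,C>0$ such that, for every homeomorphism $h$ supported in $K$ with $|h|<\delta$:*

1. *$\operatorname{supp}W(h)\subset V$ and $|W(h)|\le C|h|$;*
2. *if $h$ is a symplectic diffeomorphism, then $hW(h)^{-1}$ is the end point of a Hamiltonian path whose Hofer length and size are at most $C|h|$.*

The map $\theta$ need not be symplectic or preserve volume. Part (2) extends the Hofer approximation lemmas of [CHS1] and [Al] to all dimensions, with a linear bound. Theorem II has two further consequences.

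**Theorem III.** *Let $M$ be diffeomorphic to $\mathbb R^{2n}$, with any symplectic form. Let $K\subset M$ be compact and $\mathcal U$ an open cover of $M$. There are Hamiltonian words $W_1,\dots,W_m$, sets $U_j\in\mathcal U$ and constants $\delta,C>0$ such that every homeomorphism $h$ supported in $K$ with $|h|<\delta$ satisfies*
$$h=W_1(h)\cdots W_m(h),\qquad \operatorname{supp}W_j(h)\subset U_j,\qquad |W_j(h)|\le C|h| .$$
*If $M$ is a round ball in the standard $\mathbb R^{2n}$ and $h\in Ham^c(M)$, then $W_j(h)\in Ham^c(U_j)$.*

The factors depend continuously on $h$. They lie in every group that contains $h$ and is normalized by $Ham^c$. Thus the same formula fragments symplectic homeomorphisms, Hamiltonian homeomorphisms and isotopies. The theorem also applies inside any smoothly embedded open ball of any symplectic manifold.

**Theorem IV.** *Let $M$ be diffeomorphic to $\mathbb R^{2n}$, and let $V$ be a neighborhood of a point $p$. Every $h\in\overline{Ham}{}^c$ can be written $h=uw$, where $u\in Hameo^c$ and $w$ is supported in $V$ and smooth on $M\setminus\{p\}$.*

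For closed manifolds we prove the following.

**Theorem V.** *Let $M$ be closed.*

1. *The subgroup generated by the groups $Sympeo_0^c(M\setminus\{p\})$, $p\in M$, has nilpotent image in $Sympeo(M)/Hameo(M)$, of class at most $2n$.*
2. *Let $G$ be $Sympeo_0(M)$ or $\overline{Ham}(M)$. If $h\in\gamma_{6n+1}(G)$, then $h\times id\times id\in Hameo(M\times M\times M)$.*

Two natural statements remain unproved here. We do not remove the stabilization in Theorem V(2). We also do not decide whether $Hameo$ is proper in $\overline{Ham}$ when $n\geq2$.

Section 2 treats the calculus of words, and Section 3 proves Theorem II. Sections 4, 5 and 6 deduce the other theorems. Several ideas have precedents. Cancellation between overlapping conjugates recalls Mather's rolling-up construction [Ma]. The nilpotency argument is modeled on Whitehead's bound by the Lusternik–Schnirelmann category [Wh]. The local swap in Section 6 is due to Buhovsky, Humilière and Seyfaddini [BHS].

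**Notations**

1. $[a,b]=aba^{-1}b^{-1}$ and $[a_0,\dots,a_c]=[[a_0,\dots,a_{c-1}],a_c]$.
2. $\gamma_1(G)=G$ and $\gamma_{j+1}(G)=[\gamma_j(G),G]$. A group is nilpotent of class at most $c$ if $\gamma_{c+1}$ is trivial.
3. $Diff_0^c(M)$ is the group of end points of compactly supported smooth isotopies starting at the identity.
4. The size of a path $\lambda$ is $\max_t|\lambda(t)|$. For sufficiently small maps supported in a fixed compact set, a change of metric changes sizes by a bounded factor.
5. A *domain* is a compact submanifold of codimension zero with smooth boundary.

## §2. Hamiltonian words and $C^0$-small homeomorphisms

For $g\in Ham^c$ we have
$$|h^{-1}|=|h|,\qquad |hk|\le|h|+|k|,\qquad |ghg^{-1}|\le \operatorname{Lip}(g)\,|h| .$$
Hence each word satisfies
$$|W(h)|\le C_W|h|.\tag{2.1}$$
The composition $h\mapsto W'(W(h))$ of two words is a word, and the degrees multiply.

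Products of small maps can be computed locally.

**Lemma 2.1.** *Let $a_i,a_i'$ be homeomorphisms of size at most $\varepsilon$, with $a_i=a_i'$ on the closed ball of radius $(m+1)\varepsilon$ about $p$. Any product of $m$ letters $a_i^{\pm1}$ has the same value at $p$ as the corresponding product of the $(a_i')^{\pm1}$.*

*Proof.* If $d(q,p)\le m\varepsilon$, then $a_i^{-1}(q)$ lies in the given ball, so $a_i^{-1}(q)=(a_i')^{-1}(q)$. Every point visited in evaluating the product at $p$ is within $m\varepsilon$ of $p$. ∎

Next we compare $W(h)$ with $h$. We use the smooth fragmentation lemma [Ba1]: given an open cover, every element of $Ham^c$ is a product of time-one maps of Hamiltonians, each compactly supported in a member of the cover.

**Lemma 2.2.** *Let $W$ have degree one and let $\mathcal U$ be an open cover of $M$. Then*
$$W(h)=Z_1(h)\cdots Z_s(h)\,h,\tag{2.2}$$
*where each $Z_i$ is a word of the form*
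$$Z(h)=h^k\,[\phi_F^1,v]\,h^{-k},\qquad v=gh^{\pm1}g^{-1}.\tag{2.3}$$
*Here $k\in\mathbb Z$, $g\in Ham^c$, and $F$ is compactly supported in a member of $\mathcal U$. These data do not depend on $h$.*

*Proof.* Put $k_0=0$ and $k_i=\epsilon_1+\dots+\epsilon_i$, so that $k_r=1$. Since $g_ih^{\epsilon_i}g_i^{-1}=[g_i,h^{\epsilon_i}]h^{\epsilon_i}$,
$$W(h)=\Big(\prod_{i=1}^r h^{k_{i-1}}[g_i,h^{\epsilon_i}]h^{-k_{i-1}}\Big)h .$$
Fragment each $g_i$ and apply repeatedly the identity $[fg,v]=[f,gvg^{-1}]\,[g,v]$. ∎

**Lemma 2.3.** *Let $Z$ be as in (2.3), with $F$ compactly supported in $U$. For all sufficiently small $h$, the path*
$$Z^t(h)=h^k[\phi_F^t,v]h^{-k}$$
*is supported in a compact subset of $U$ and has size at most $C|h|$. If $h$ is a symplectic diffeomorphism, this path is generated by a Hamiltonian compactly supported in $U$, of norm at most $C|h|$.*

*Proof.* Let $A\subset U$ be a compact set containing the supports of all $F_t$. The identity $[\phi_F^t,v]=\phi_F^t\cdot v(\phi_F^t)^{-1}v^{-1}$ shows that the path is supported in $h^k(A\cup v(A))$. For small $h$ this set lies in $U$.

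The identity $[\phi_F^t,v]=\phi_F^tv(\phi_F^t)^{-1}\cdot v^{-1}$ gives the bound on the size. For symplectic $h$, the composition formulas for Hamiltonians show that the path is generated by
$$\Big(F_t-F_t\circ\big(\phi_F^t\,v^{-1}(\phi_F^t)^{-1}\big)\Big)\circ h^{-k}.$$
This function is supported in the same set. It is bounded by a constant times $|h|$, because $F$ is Lipschitz. ∎

## §3. The compression theorem

**Definition 3.1.** Let $K$ be compact and $V$ open. We write $K\prec V$ if there are an open set $O\supset K$, a word $W$ of degree one and $\delta>0$ such that
$$\operatorname{supp}h\subset O,\quad |h|<\delta\quad\Longrightarrow\quad \operatorname{supp}W(h)\subset V .$$
For compact $L$, we write $K\preceq L$ if $K\prec V$ for every open $V\supset L$.

The following properties come directly from the definition. The last uses composition of words and (2.1).

- **(P1)** If $K\prec V$, then $K'\prec V$ for every compact $K'$ in some neighborhood of $K$.
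- **(P2)** If $K\subset L$, then $K\preceq L$. Also $K\preceq g(K)$ for $g\in Ham^c$.
- **(P3)** If $K\preceq L$ and $L\prec V$, then $K\prec V$. In particular $\preceq$ is transitive.

The basic move uses three conjugates. It moves one part of the support while leaving the other in place, and the two parts are allowed to overlap afterwards.

**Lemma 3.2.** *Let $L,R$ be compact and $e,f\in Ham^c$. Suppose that $e=id$ near $R$ and $e=f$ near $L$. Then*
$$L\cup R\preceq L\cup f(R).$$

*Proof.* Let $V\supset L\cup f(R)$ be open. Replace $L$ and $R$ by compact neighborhoods so small that the hypotheses and this inclusion still hold. It then suffices to treat small $h$ supported in $K=L\cup R$. Put
$$h_e=ehe^{-1},\qquad h_f=fhf^{-1},\qquad W(h)=h\,h_e^{-1}\,h_f .$$
This word has degree one. The map $h_e$ is supported in $e(L)\cup R$, and $h_f$ in $e(L)\cup f(R)$.

Fix $p\notin L\cup f(R)$. There are three cases. In each, the stated identities hold on a neighborhood of $p$ independent of $h$, once $|h|$ is small enough.

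*Case 1: $p\in R$.* Since $e=id$ near $p$, we have $h_e=h$ near $p$. Also $e^{-1}(p)=p\notin L$, so $p\notin e(L)\cup f(R)$. Hence $h_f=id$ near $p$.

*Case 2: $p\notin R$ and $p\in e(L)$.* Then $p\notin K$, so $h=id$ near $p$. Since $e=f$ near $e^{-1}(p)$, we have $h_e=h_f$ near $p$.

*Case 3: $p\notin R$ and $p\notin e(L)$.* All three maps are the identity near $p$.

By Lemma 2.1, $p$ has a neighborhood on which $W(h)=id$ for all sufficiently small $h$. Finitely many such neighborhoods cover the compact set $(K\cup e(K)\cup f(K))\setminus V$. As $W(h)$ is supported in $K\cup e(K)\cup f(K)$, its support lies in $V$ for small $h$. ∎

We use this move to fold a protruding box back onto a half-space. Darboux coordinates are written $(x,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{2n-2}$, with $\omega=dx\wedge dy+\omega_z$.

**Lemma 3.3 [Folding Lemma].** *Let $P$ be a Darboux chart containing $\Pi=[-5b,5b]^2\times Z$, where $b>0$ and $Z$ is compact. Let $L\subset M$ be compact with $L\cap P=\{x\le0\}\cap P$, and put*
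$$R=[0,b]\times[-b,b]\times Z .$$
*Then $L\cup R\preceq L$.*

*Proof.* Let $V\supset L$ be open. Choose $\eta\in(0,b)$ with
$$[-b,\eta]\times[-b,5b]\times Z\subset V,\tag{3.1}$$
and a function $\chi\in C_c^\infty(P)$ equal to $1$ near $\Pi$. We first shear $R$ into an overhang, and then lower the overhang onto $L$.

*Step 1.* Take a smooth $\sigma:\mathbb R\to[0,4b]$ with $\sigma=0$ for $x\le0$ and $\sigma=4b$ for $x\ge\eta$. With the appropriate sign, the Hamiltonian $\pm\chi\int_0^x\sigma$ moves points of $R$ by
$$(x,y,z)\mapsto(x,y+t\sigma(x),z),\qquad 0\le t\le1,$$
and fixes $L$ pointwise. Let $R_1$ be the image of $R$ at time one. By (P2),
$$L\cup R\preceq L\cup R_1.\tag{3.2}$$
The set $R_1$ lies in $[0,b]\times[-b,5b]\times Z$. Its points satisfy
$$x\ge\eta\ \Rightarrow\ y\ge3b,\qquad\qquad y\ge\tfrac32b\ \Rightarrow\ x>0.\tag{3.3}$$

*Step 2.* Take a smooth $\tau:\mathbb R\to[0,b]$ with $\tau=0$ for $y\le2b$ and $\tau=b$ for $y\ge3b$. Choose the sign of $F=\pm\chi\int_0^y\tau$ so that its flow $f^t$ is
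$$(x,y,z)\mapsto(x-t\tau(y),y,z)$$
as long as the trajectory stays in $\Pi$. Put $f=f^1$. A point of $R_1$ either has $x<\eta$, or has $y\ge3b$ and is sent into $\{x\le0\}$. By (3.1),
$$f(R_1)\subset V.\tag{3.4}$$

*Step 3.* Let $T=R_1\cap\{y\ge\frac32b\}$. By (3.3), $f^{-t}(T)\subset\Pi\cap\{x>0\}$ for $0\le t\le1$, so $f^{-t}(T)$ misses $L$. Therefore the compact set
$$L^*=\bigcup_{0\le t\le1}f^t(L)$$
is disjoint from $T$. Choose a smooth function $\beta$ equal to $1$ near $L^*$ and $0$ near $T$, and let $e$ be the time-one map of $\beta F$.

Then $e=f$ near $L$. The function $\beta F$ vanishes near $T$ by the choice of $\beta$. It vanishes near the rest of $R_1$ because $F=0$ for $y\le 2b$. Hence $e=id$ near $R_1$, and Lemma 3.2 gives
$$L\cup R_1\preceq L\cup f(R_1).$$
Together with (3.2) and (3.4), this proves $L\cup R\prec V$. ∎

**Proposition 3.4.** *For every domain $D$ there is a compact $D'\subset\operatorname{Int}D$ with $D\preceq D'$.*

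*Proof.* We may assume $\partial D\ne\emptyset$. Write $D=\{u\le0\}$, with $0$ a regular value of $u$. By Lemma A.1(1), each point of $\partial D$ is the center of a Darboux chart with $x=u$. This chart contains a box $[-7b,7b]^2\times3Z$, where $Z$ is a closed ball centered at $0$.

Cover $\partial D$ by finitely many of the inner boxes $(-b,b)^2\times\operatorname{Int}Z$. Choose smooth $\rho_1,\dots,\rho_m\ge0$, with $\rho_j$ compactly supported in the $j$-th inner box and $\sum\rho_j>0$ on $\partial D$. For $\varepsilon>0$ set
$$u_j=u+\varepsilon(\rho_1+\dots+\rho_j),\qquad D_j=\{u_j\le0\}.$$
These compact sets decrease from $D_0=D$ to $D_m\subset\operatorname{Int}D$.

For small $\varepsilon$, Lemma A.1(2) replaces the $j$-th chart by a nearby Darboux chart, defined on $(-6b,6b)^2\times\operatorname{Int}(2Z)$, in which $x=u_j$. In this chart $D_j=\{x\le0\}$, and $\operatorname{supp}\rho_j$ still lies in $[-b,b]^2\times Z$. Therefore
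$$D_{j-1}\setminus D_j\subset\operatorname{supp}\rho_j\cap\{x>0\}\subset[0,b]\times[-b,b]\times Z .$$
The Folding Lemma and (P2) give $D_{j-1}\preceq D_j$. Take $D'=D_m$ and use transitivity. ∎

*Proof of Theorem II.* Let $\theta_t$ be an isotopy from the identity to $\theta$. Choose a domain $D$ with $K\subset D\subset\theta^{-1}(V)$, and put $D_t=\theta_t(D)$.

Fix $t$. By Proposition 3.4, $D_t\prec V'$ for an open set $V'$ whose closure is a compact subset of $\operatorname{Int}D_t$. For all $s,s'$ close enough to $t$, we have $D_s\prec V'$ by (P1), and $V'\subset D_{s'}$. Hence $D_s\preceq D_{s'}$.

Compactness of $[0,1]$ and transitivity give $K\preceq D_0\preceq D_1$. Since $D_1\subset V$, we obtain $K\prec V$. With (2.1), this is assertion (1).

For (2), formula (2.2) gives $hW(h)^{-1}=Z_s(h)^{-1}\cdots Z_1(h)^{-1}$. Apply Lemma 2.3 to each factor. Size and Hofer length are both subadditive under products of paths and invariant under inversion. ∎

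## §4. Fragmentation and isolated singularities

In this section $M$ is diffeomorphic to $\mathbb R^{2n}$. Every compact set can then be smoothly isotoped into every nonempty open set.

**Remark 4.1.** Suppose that $M$ is a round ball centered at the origin, and that $h$ is supported in a smaller closed concentric ball $K$. Put $h_s(x)=s\,h(x/s)$ for $0<s\le1$. Then $h_s\to id$ as $s\to0$, which shows that $Sympeo^c=Sympeo^c_0$.

If $h$ is a symplectic diffeomorphism, then $s\mapsto h_s$ is a symplectic isotopy supported in $K$. It is generated by Hamiltonians supported in $K$, so $hh_s^{-1}\in Ham_K$. Letting $s\to0$ and taking closures gives $Sympeo^c=\overline{Ham}{}^c$.

*Proof of Theorem III.* Choose a nonempty open $V$ contained in a member of $\mathcal U$, and let $W$ be the word given by Theorem II. By Lemma 2.2,
$$h=Z_s(h)^{-1}\cdots Z_1(h)^{-1}\,W(h).$$
Each factor is a word. For small $h$, each is supported in a member of $\mathcal U$, by Lemma 2.3 and the choice of $V$. The size estimates are (2.1).

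Now let $M$ be a round ball and $h\in Ham^c(M)$. Take $V$ to be a small concentric ball. Lemma 2.3 shows that each $Z_i(h)$ is Hamiltonian in the relevant member of $\mathcal U$. The last factor $\psi=W(h)$ belongs to $Ham^c(M)$ and is supported in $V$. By Remark 4.1, $\psi\psi_s^{-1}\in Ham^c(V)$ for every $s$. Rescaling a Hamiltonian isotopy for $\psi$ shows that $\psi_s\in Ham^c(V)$ for small $s$. Hence $\psi\in Ham^c(V)$. ∎

The next proof distributes the successive errors of a smooth approximation among disjoint balls. Infinite products of this kind are used in dimension two in [LR].

*Proof of Theorem IV.* Choose a compact $K$ and maps $\Phi_0,\Phi_1,\ldots\in Ham_K$ converging to $h$, together with their inverses. Let $B$ be a relatively compact open set diffeomorphic to $\mathbb R^{2n}$ and containing $K\cup\{p\}$. Choose pairwise disjoint open balls $V_i$ converging to $p$, with closures in $(B\cap V)\setminus\{p\}$. Apply Theorem II in the manifold $B$ to $K$ and $V_i$, obtaining $W_i,\delta_i,C_i$.

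The family $\{\Phi_j\}$ is uniformly equicontinuous. So there are $\varepsilon_i\in(0,2^{-i})$ such that
$$|v|\le\varepsilon_i\quad\Longrightarrow\quad|\Phi_jv\Phi_j^{-1}|\le2^{-i}\ \text{ for all }j .$$
After passing to a subsequence, $\varphi_i=\Phi_{i-1}^{-1}\Phi_i$ satisfies $|\varphi_i|<\min(\delta_i,\varepsilon_i/C_i)$ for all $i\ge1$.

Put $w_i=W_i(\varphi_i)$. These diffeomorphisms are supported in the disjoint balls $V_i$. Their products $w_1\cdots w_i$ converge to a homeomorphism $w$ that is supported in $V$ and smooth away from $p$. The Hamiltonian diffeomorphisms $u_i=\Phi_i(w_1\cdots w_i)^{-1}$ converge to $u=hw^{-1}$, together with their inverses. Moreover $u_0=\Phi_0$, and
$$u_i=\big(\Phi_{i-1}\,\varphi_iw_i^{-1}\,\Phi_{i-1}^{-1}\big)\,u_{i-1}.$$
By Theorem II(2), the factor in parentheses is the end point of a Hamiltonian path $\mu_i$ whose size and Hofer length are at most $2^{-i}$. Its Hamiltonian is supported in $\overline B$.

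Let $t_i=1-2^{-i-1}$. Define $\lambda$ on $[0,t_0]$ to be a Hamiltonian path from $id$ to $u_0$, generated in $K$. On $[t_{i-1},t_i]$ let $\lambda$ traverse the path $\mu_i\,u_{i-1}$. Parametrize each piece to be constant near its ends; this does not change Hofer length.

The sizes of the $\mu_i$ tend to zero, and the maps $u_i^{\pm1}$ are equicontinuous. Hence $\lambda$ and $\lambda^{-1}$ extend continuously to $t=1$, with $\lambda(1)=u$. The stopped paths $t\mapsto\lambda(\min(t,t_i))$ are smooth Hamiltonian paths and converge to $\lambda$, together with their inverses. Their Hamiltonians $H_i$ are supported in $\overline B$ and satisfy $\|H_j-H_i\|\le2^{-i}$ for $j>i$. Thus $u\in Hameo^c$. ∎

In particular, if $Hameo^c$ is proper in $\overline{Ham}{}^c$ for a ball, then some map with a single singular point lies outside it.

## §5. Normal subgroups of the group of symplectic homeomorphisms

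In this section $M$ is non-compact. We begin with the bounds on $c(M)$.

**Lemma 5.1.** *Suppose that every compact subset of $M$ lies in a domain built from handles of index at most $k<2n$. Then*
$$c(M)\le\Big\lfloor\frac{2n}{2n-k}\Big\rfloor .$$
*In particular $c(M)\le2n$ always. If $M$ is diffeomorphic to $Y\times\mathbb R$, then $c(M)=1$.*

*Proof.* Let $D$ be such a domain. A descending gradient flow, cut off outside $D$, moves $D$ into any neighborhood of a compact set $X$. This set is a finite union of submanifolds of dimension at most $k$, namely the descending manifolds of the critical points.

The small diagonal in $M^{c+1}$ has codimension $2nc$. If $(c+1)k<2nc$, transversality gives $\theta_0',\dots,\theta_c'\in Diff_0^c(M)$ with $\bigcap\theta_j'(X)=\emptyset$. The same then holds for a neighborhood of $X$, and we compose with the flow. The inequality is satisfied by $c=\lfloor 2n/(2n-k)\rfloor$.

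Each compact set lies in a connected domain with nonempty boundary, and such a domain has a handle decomposition without handles of index $2n$. So $k=2n-1$ is always allowed. In $Y\times\mathbb R$, a cut-off translation displaces any given compact set. ∎

Weinstein manifolds allow $k=n$, and subcritical ones allow $k=n-1$.

Let $S\subset Ham^c$ be the group of time-one maps of Hamiltonians with $\int_0^1\!\int_M H_t\,\omega^n\,dt=0$. We use Banyaga's theorem that $S$ is a nonabelian simple group [Ba1]. For any group $G$ with $Ham^c\subset G\subset Sympeo^c$, let $N(G)$ be the normal closure of $S$ in $G$. By the theorem of Oh and Müller,
$$N(G)\subset Hameo^c .\tag{5.1}$$

**Lemma 5.2.** *For $h\in G$ and a word $W$ of degree one, $W(h)\equiv h$ modulo $N(G)$.*

*Proof.* Let $g\in Ham^c$. Choose $g'\in Ham^c$, supported away from $\operatorname{supp}h$, such that $gg'\in S$. This is possible because $M\setminus\operatorname{supp}h$ is open and nonempty, so it carries Hamiltonians of any prescribed integral. Then
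$$ghg^{-1}=(gg')h(gg')^{-1}\equiv h .$$
Apply this to each factor of $W$. ∎

**Proposition 5.3.** *Let $K$ be compact and $c\ge c(M)$. There is $\delta>0$ such that, if $a_0,\dots,a_c\in G$ are supported in $K$ and have size less than $\delta$, then*
$$[a_0,\dots,a_c]\in N(G).$$

*Proof.* Choose $\theta_j$ with $\bigcap_{j=0}^c\theta_j(K)=\emptyset$. Choose relatively compact open sets $V_j\supset\theta_j(K)$ whose closures still have empty intersection. By compactness there is $r>0$ such that every closed ball of radius $r$ misses at least one $\overline{V_j}$.

Let $W_j$ be the word given by Theorem II for $K$ and $V_j$, and put $b_j=W_j(a_j)$. By Lemma 5.2,
$$[a_0,\dots,a_c]\equiv[b_0,\dots,b_c]\pmod{N(G)}.$$
For small $\delta$, each $b_j$ is supported in $V_j$ and has size as small as we wish compared with $r$. Given $p\in M$, some $b_j$ is the identity on the ball of radius $r$ about $p$. By Lemma 2.1 we may replace that entry by $id$ when evaluating $[b_0,\dots,b_c]$ at $p$. An iterated commutator with a trivial entry is trivial. Hence $[b_0,\dots,b_c]=id$. ∎

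The following is the classical displacement argument; compare [Ep], [Fa].

**Lemma 5.4.** *Every nontrivial subgroup $E\subset G$ normalized by $N(G)$ contains $N(G)$. In particular, $N(G)$ is simple and is the smallest nontrivial normal subgroup of $G$.*

*Proof.* Take $id\ne h\in E$ and an open ball $U$ with $h(U)\cap U=\emptyset$. Choose noncommuting $a,b\in S$ supported in $U$. The element $[a,h]=a\cdot ha^{-1}h^{-1}$ lies in $E$. Its second factor is supported in $h(U)$ and so commutes with $a$ and $b$. Thus
$$[a,b]=[[a,h],b]\in E\cap S .$$
So $E\cap S$ is a nontrivial normal subgroup of $S$, and $S\subset E$.

The same reasoning applies to $g^{-1}Eg$ for each $g\in G$. Hence $E$ contains every conjugate of $S$. ∎

*Proof of Theorem I.* Put $N=N(G)$ and $c=c(M)$. By Lemma 5.4 and (5.1), it remains to study $G/N$.

Every $h\in G$ admits a compact set $K$ with the following property: for each $\delta>0$, $h$ is a product of elements of $G$ that are supported in $K$ and have size less than $\delta$. For $Sympeo_0^c$, subdivide a path from $id$ to $h$. For $\overline{Ham}{}^c$, write $h=(h\varphi^{-1})\varphi$ with $\varphi\in Ham_K$ close to $h$, and subdivide a Hamiltonian path to $\varphi$.

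Given $h_0,\dots,h_c\in G$, choose one $K$ that works for all of them, and take $\delta$ from Proposition 5.3. Let $A\subset G/N$ be generated by the classes of the elements of $G$ supported in $K$ and of size less than $\delta$. All commutators $[a_0,\dots,a_c]$ of these generators are trivial. Such commutators normally generate $\gamma_{c+1}(A)$, so $\gamma_{c+1}(A)$ is trivial.

Since $A$ contains the classes of the $h_j$, we get $[h_0,\dots,h_c]\in N$. This proves $\gamma_{c+1}(G)\subset N$.

If $c=1$, then $N$, being nonabelian and simple, satisfies
$$N=[N,N]\subset[Hameo^c,Hameo^c]\subset[G,G]\subset N .\qquad∎$$

**Corollary 5.5.** *On a non-compact symplectic manifold, each of $Sympeo_0^c$, $\overline{Ham}{}^c$ and $Hameo^c$ is simple if and only if it is perfect. If $c(M)=1$, then $Hameo^c$ is simple if and only if it equals $[Sympeo_0^c,Sympeo_0^c]$.*

*Proof.* Each of these groups contains a simple normal subgroup $N$ from Theorem I with nilpotent quotient. A perfect nilpotent group is trivial, so a perfect group in the list equals its $N$. Conversely, a nonabelian simple group is perfect. For the last statement, use $N=[Sympeo_0^c,Sympeo_0^c]$. ∎

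Thus the two questions in [OM, Problem (4)] are equivalent for balls of every dimension.

**Remark 5.6.** The group $G/N$ need not be abelian. Let $M$ be the interior of a torus with an open disc removed, and $G=Sympeo_0^c$. The Calabi homomorphism extends to $Hameo^c$, where it is given by the integral of the Hamiltonian [CHMSS1]. This extension is invariant under conjugation by $G$, so it vanishes on $N$.

On the other hand, take two compactly supported symplectic isotopies whose fluxes have nonzero cup product. The commutator of their end points has nonzero Calabi invariant [Ro]. So the class of $G/N$ is exactly $2=2n$ in this example.

## §6. The closed case and open problems

Now let $M$ be closed. Theorem II gives no information when $K=M$, so we first need an open set on which the maps are the identity. Extension by the identity embeds $Hameo^c(M\setminus\{p\})$ in $Hameo(M)$.

*Proof of Theorem V.* (1) The group $Ham(M)$ acts transitively on $M$ and lies in $Hameo(M)$. Therefore the groups $Sympeo^c_0(M\setminus\{p\})$ all have the same image in $Sympeo(M)/Hameo(M)$. This image is nilpotent of class at most $2n$, by Theorem I.

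(2) Fix $p\in M$. In Darboux coordinates centered at $p$, the swap $(x,x')\mapsto(x',x)$ is unitary, hence the time-one map of a quadratic Hamiltonian. Cutting off gives $\rho\in Ham(M\times M)$ equal to the swap near $(p,p)$.

As observed in [BHS], for small $h$ the commutator $[h\times id,\rho]$ agrees with $h\times h^{-1}$ on a fixed neighborhood of $(p,p)$. Indeed, $\rho(h^{-1}\times id)\rho^{-1}=id\times h^{-1}$ there. For $h\in Sympeo(M)$, this commutator is a Hamiltonian homeomorphism, by normality.

Put $X=M^3$ and $q=(p,p,p)$, and define
$$a(h)=\big([h\times id,\rho]^{-1}\,(h\times h^{-1})\big)\times id .$$
Let $b(h)$ be the same map with the second and third factors of $X$ interchanged. Modulo $Hameo(X)$,
$$a(h)\equiv h\times h^{-1}\times id,\qquad b(h)\equiv h\times id\times h^{-1}.\tag{6.1}$$

For small $h$, both maps have size at most $C|h|$ and are supported in a fixed compact set $K\subset X\setminus\{q\}$. They belong to $Sympeo_K$: apply the same formulas to symplectic diffeomorphisms converging to $h$.

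We have $c(X\setminus\{q\})\le6n$. Proposition 5.3 for the group $Sympeo^c(X\setminus\{q\})$, together with (5.1), gives
$$[a(h_0),b(h_1),a(h_2),\dots,a(h_{6n})]\in Hameo(X)$$
for all sufficiently small $h_j\in Sympeo(M)$. By (6.1), this commutator is congruent to
$$[h_0,\dots,h_{6n}]\times id\times id ,$$
because the commutators in the second and third factors each have a trivial entry.

Finally, $G$ is generated by elements of arbitrarily small size, as in the proof of Theorem I. The homomorphism
$$G\to Sympeo(X)/Hameo(X),\qquad h\mapsto h\times id\times id,$$
kills all commutators of $6n+1$ sufficiently small generators. It therefore kills $\gamma_{6n+1}(G)$. ∎

We end with the questions left open by this work.

**Problems**

1. For closed $M$, is $Sympeo_0(M)/Hameo(M)$ nilpotent? By Theorem V(1), it would suffice to show that $Sympeo_0(M)$ is generated by $Hameo(M)$ and the groups $Sympeo_0^c(M\setminus\{p\})$.
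2. For $n\ge2$, is $Sympeo^c(B^{2n})$ perfect? By Corollary 5.5 this is equivalent to its simplicity.
3. For $n\geq2$, does $Hameo^c(B^{2n})$ contain every element of $Sympeo^c(B^{2n})$ that is smooth away from one point? By Theorem IV this is equivalent to the equality of the two groups.
4. Is $Sympeo_0^c/Hameo^c$ abelian for every non-compact $M$?

## Appendix: Darboux charts with a prescribed coordinate

By a *box* we mean a product $[-a,a]^2\times Z\subset\mathbb R^{2n}$, where $Z$ is a closed ball centered at $0$.

**Lemma A.1.**

1. *If $u(p)=0$ and $du(p)\ne0$, there is a Darboux chart centered at $p$ in which $x=u$.*
2. *Let $Q,Q'$ be boxes with $Q\subset\operatorname{Int}Q'$. If $v$ is sufficiently $C^\infty$-close to $x$ on $Q'$, there is a symplectic embedding $\Psi_v:Q\to Q'$ with $v\circ\Psi_v=x$. Moreover, $\Psi_v$ tends to the inclusion as $v\to x$.*

*Proof.* Part (1) is the classical construction of Darboux coordinates from a given first coordinate; see [Ar, §43].

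For (2), define the vector field $\xi$ by $\xi\rfloor\omega=-dv$. It is close to $\partial_y$. Let $\bar x(x,z)$ be the solution of $v(\bar x,0,z)=x$, and put
$$\Psi_v(x,y,z)=\exp(y\xi)\big(\bar x(x,z),0,z\big).$$
For $v$ close to $x$, this map is defined on $Q$ and is $C^\infty$-close to the inclusion, so it is an embedding. The flow of $\xi$ preserves $v$, so $v\circ\Psi_v=x$.

Both $\Psi_v^*\omega$ and $\omega$ are invariant under $\partial_y$. Both have contraction $-dx$ with $\partial_y$, and both restrict to $\omega_z$ on $\{y=0\}$. Hence they are equal. ∎
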